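\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{rem}{Remark}
\newtheorem{example}{Example}

\newcommand{\E}{\mathbb{E}}
\newcommand{\mmse}{\mathsf{mmse}}
\newcommand{\Var}{\mathsf{Var}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\defined}{\triangleq}
\newcommand{\etal}{\textit{et al.}}

\title{When Two-Party Differential Privacy Needs Oblivious Transfer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two parties who compute on their joint data under differential privacy can be more accurate if they have oblivious transfer (OT). We ask when OT is also necessary. For every task with fixed finite alphabets, we show that a polynomial-time protocol that beats the best statistically private protocol by a constant implies infinitely-often OT, provided that one input is a bit or the number of rounds is constant. Without either proviso, the same holds for protocols that beat a natural relaxation of statistical privacy. In particular, OT is necessary for every constant improvement in the accuracy of AND, a case left open by Haitner, Mazor, Shaltiel and Silbak. The proof shows that, unless OT exists, the principal inertia components of the two parties' views, as seen by efficient estimators, are all zero or one. We also determine exactly which mechanisms with one-bit inputs yield OT through a reduction that uses only the outputs of the protocol. For AND, such reductions have a sharp threshold strictly between the statistical and the centralized optimum.
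\end{abstract}

\section{Introduction}

Data that should be analyzed jointly is often held separately. Two hospitals may wish to know whether a patient appears in both of their registries, while neither is allowed to learn much about the other's records. Differential privacy \cite{dmns} makes this requirement precise, and the accuracy that it permits depends on the resources of the parties. With oblivious transfer (OT), they can emulate a trusted curator, at the price of assuming that each of them is computationally bounded \cite{bno,mprv}. If privacy must hold against unbounded parties, accuracy can be much lower \cite{mmprtv,gmps}.

OT is a strong assumption, and it is natural to ask whether a weaker one can recover part of the lost accuracy. Goyal \etal~\cite{gkmps} posed this question and gave a partial answer for XOR. Haitner, Mazor, Shaltiel and Silbak \cite{hmss} settled XOR up to a constant factor, and left AND as an open problem. More recently, Haitner \etal~\cite[Section~1.2]{hmsty} named a characterization covering more, or even all, functionalities as the main remaining challenge. The existing reductions each exploit the algebra of one particular function.

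Our approach comes from the estimation-theoretic analysis of privacy by Wang, Vo, Calmon, M\'edard, Duffy and Varia \cite{wang}. They measure both utility and privacy by the minimum mean-squared error (MMSE) of estimating functions of a hidden variable, and they control all such errors at once through the \emph{principal inertia components} (PICs) of a conditional expectation operator. We apply this idea to the two views of a protocol, with estimators restricted to polynomial time. A PIC strictly between zero and one turns out to yield OT. If there is no such PIC, the protocol is in effect a public exchange of messages, whatever function it computes.

Below we summarize the results, review earlier work, and fix notation.

\subsection{Overview and Main Contributions}

Alice holds $x\in\calX$ and Bob holds $y\in\calY$. The input and output alphabets are finite, and neither they nor the privacy level $\epsilon>0$ depend on the security parameter $\kappa$. Parties are semi-honest. Efficient algorithms are uniform, probabilistic and polynomial-time (PPT). We write $\theta\defined e^{\epsilon}$ and $\Theta\defined\theta+1/\theta$.

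\subsubsection*{All Finite Tasks}
In Section~\ref{sec:views} we attach to every efficient protocol a \emph{limit source}, which records everything that efficient algorithms can compute from each view. Theorem~\ref{thm:dichotomy} shows that either this source is conditionally independent given its common part, or OT exists for infinitely many values of $\kappa$. Theorem~\ref{thm:main} deduces that, without such OT, computational privacy gives no constant gain over statistical privacy when one input is a bit or the number of rounds is constant. For all other protocols, it gives no constant gain over the class of \emph{separable} mechanisms.

\subsubsection*{Reductions That Use Only Outputs}
The reduction just described runs a nearly optimal estimator on the view, and it is not constructive. The reduction of \cite{hmss} uses only inputs and outputs. In Section~\ref{sec:boxes} we determine the exact power of reductions of this second kind, for mechanisms with one-bit inputs and a common output. Theorem~\ref{thm:box} shows that one exists if and only if one of four explicit inequalities fails for some output.

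\subsubsection*{The AND Function}
Section~\ref{sec:and} applies both results to AND. Statistically private protocols reach accuracy
\begin{equation}\label{eq:a0}
a_0\defined\frac{\theta(\theta^2+\theta+2)}{(1+\theta)^3}
\end{equation}
and no more \cite{gmps,kov}, while a curator reaches $\theta/(1+\theta)$. Theorem~\ref{thm:and} shows that every constant improvement on $a_0$ implies infinitely-often OT. It also gives the exact threshold $a^*$ for output-only reductions, and shows that $a_0<a^*<\theta/(1+\theta)$. Thus there is a range of accuracies in which OT is necessary, but no output-only reduction can prove it.

\subsection{Related Work}

Goyal \etal~\cite{gmps} found the statistical optimum for AND and XOR and showed that beating it requires one-way functions. Kairouz \etal~\cite{kov} proved that randomized response is optimal among statistically private protocols with one-bit inputs. Khurana \etal~\cite{kms} ruled out black-box constructions of optimally accurate protocols from key agreement. We know of no earlier result that derives OT from a nontrivial accuracy for AND.

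For XOR, near-optimal accuracy implies OT \cite{gkmps}. Advantage $C\epsilon^2$, for a large constant $C$, implies infinitely-often key agreement \cite{hnoss} and in fact OT \cite{hmss}. For the inner product of $n$-bit vectors, error $o(\sqrt n)$ implies key agreement \cite{hmst}, and error of order $n^{1/6}$ implies OT \cite{hmsty}. These results allow $\epsilon$ to vanish or the input to grow, so ours do not subsume them.

Several of our tools have earlier sources. Haitner \etal~\cite{hnoss} introduced the use of a nearly best efficient forecaster on an infinite set of security parameters, and obtained a dichotomy for key agreement. Our limit source develops that idea for internal views. For fully specified finite sources and channels, nontriviality is known to imply statistically secure OT \cite{ck,kilian}. The repetition step in Lemma~\ref{lem:amp} is due to Maurer \cite{maurer}, and was used for OT in \cite{wul09,hmss}. Side information that only a corrupted party sees was studied in \cite{dks,wul07}. Lemma~\ref{lem:shield} is a ``less noisy'' comparison in the $\chi^2$ form of \cite{mp}. Such comparisons have been used to bound secret-key rates \cite{ggk}.

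\subsection{Notation}

We write $\|Z\|\defined(\E Z^2)^{1/2}$ and $\mmse(Z|V)\defined\|Z-\E[Z|V]\|^2$. A \emph{source} is a pair of random variables $(U,V)$, of which Alice sees $U$ and Bob sees $V$. All $\sigma$-algebras are completed. A protocol is \emph{finite} if it uses a bounded number of samples, coins and message bits. The biased coins of a finite protocol can be replaced by fair ones at an arbitrarily small cost in error, and we do this without comment. For a sequence $U$, its first $k$ entries are denoted by $U_{\le k}$.

\section{Principal Inertia Components and Oblivious Transfer}
\label{sec:pic}

The PICs of a finite source are the squared singular values of the operator $\phi\mapsto\E[\phi(U)|V]$ on zero-mean functions; see \cite{wang} and the references there. If $f$ and $g$ are the unit singular vectors for a PIC $\lambda$, then $\E[fg]=\sqrt\lambda$ and $\|\E[f|V]\|=\|\E[g|U]\|=\sqrt\lambda$. Hence
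\begin{equation}\label{eq:criterion}
\E[\phi(U)\psi(V)]>\|\E[\phi(U)|V]\|\cdot\|\E[\psi(V)|U]\|
\end{equation}
holds for $(\phi,\psi)=(f,g)$ exactly when $0<\lambda<1$. The left side of \eqref{eq:criterion} measures agreement, and the right side is the product of two leakages. The inequality makes sense for infinite sources as well.

\begin{defn}
The \emph{common part} of a source is $\calW\defined\sigma(U)\cap\sigma(V)$. The source is \emph{trivial} if $U$ and $V$ are conditionally independent given $\calW$.
\end{defn}

\begin{lem}\label{lem:trivial}
If a source is not trivial, then \eqref{eq:criterion} holds for some $\phi,\psi$ with values in $[-1,1]$.
\end{lem}
\begin{proof}
See Appendix~\ref{app:trivial}.
\end{proof}

\begin{defn}
Suppose that a protocol gives Alice $m_0,m_1\in\{\pm1\}$ and gives Bob $c\in\{0,1\}$ and $m\in\{\pm1\}$. It is an \emph{$\eta$-secure OT} if $\Pr(m\ne m_c)\le\eta$, no predictor guesses $c$ from Alice's view with probability above $(1+\eta)/2$, and no predictor guesses $m_{1-c}$ from Bob's view with probability above $(1+\eta)/2$.

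A PPT protocol is \emph{computationally $\eta$-secure on} $K\subseteq\mathbb N$ if, for each PPT predictor, these bounds hold for all large $\kappa\in K$. It is an \emph{OT on $K$} if this is so with $\eta=\kappa^{-j}$ for every $j$. An \emph{infinitely-often OT} (io-OT) is an OT on some infinite set.
\end{defn}

We use two known results.

\begin{fact}[Cr\'epeau and Kilian \cite{ck}]\label{fact:ck}
For every $\eta>0$, there is a finite $\eta$-secure OT that uses independent samples of a pair of uniform signs with correlation $1/2$.
\end{fact}

\begin{fact}[Wullschleger \cite{wul07}]\label{fact:wul}
There is an absolute constant $\eta_0>0$ such that every PPT protocol that is computationally $\eta_0$-secure on $K$ can be compiled into an OT on $K$.
\end{fact}

In \cite{wul07} the predictors are also told whether $m=m_c$, which changes their success probability by at most $\eta$. The result is stated there for $K=\mathbb N$. Its reduction keeps the security parameter fixed, so it applies to every $K$.

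The next lemma turns \eqref{eq:criterion} into OT. Its protocol needs only upper bounds on the leakages, which will matter in Section~\ref{sec:boxes}.

\begin{lem}\label{lem:amp}
Let $r>\ell_A\ell_B$ and $\eta>0$, and let $\phi,\psi$ take values in a given finite subset of $[-1,1]$. There is a finite protocol that reads only the values $\phi(U)$ and $\psi(V)$ of independent samples, and is an $\eta$-secure OT for every source with
\[
\E[\phi\psi]=r,\qquad \|\E[\psi|U]\|\le\ell_A,\qquad \|\E[\phi|V]\|\le\ell_B .
\]
Security holds against predictors that see their party's samples in full.
\end{lem}
\begin{proof}
See Appendix~\ref{app:amp}.
\end{proof}

\section{Reductions That Use the View:\\ A Dichotomy for Finite Tasks}
\label{sec:views}

In a real protocol, a curious party may run a better estimator than the honest party does. We remove this difference by giving both of them all efficient estimators at once.

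Let $\Pi$ be a PPT protocol whose only input is $1^\kappa$. A party's view consists of its coins and the messages. Append to each view an infinite private random tape. A \emph{test} is a deterministic polynomial-time machine that reads $1^\kappa$, a view and a prefix of the tape, and outputs a bit. A Boolean function of finitely many tests is a test. So is a PPT predicate of the view and of a polynomially long prefix, since it can take its coins from further along the tape.

\begin{defn}
Enumerate the tests. Let $U^\kappa,V^\kappa\in\{0,1\}^{\mathbb N}$ list their values on the views of Alice and Bob. A \emph{limit source of $\Pi$ along} an infinite set $K$ is a weak limit $(U,V)$ of $(U^\kappa,V^\kappa)$ as $\kappa\to\infty$ in $K$.
\end{defn}

The space $\{0,1\}^{\mathbb N}$ is compact and metrizable, so every infinite set has a subset along which a limit source exists. Weak convergence means that the probability of each event depending on finitely many coordinates converges.

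\begin{lem}\label{lem:transfer}
Let $(U,V)$ be a limit source of $\Pi$ along $K$. Suppose that a finite protocol reads only $U_{\le k}$ and $V_{\le k}$ from each sample, and is an $\eta$-secure OT against predictors that see their party's samples in full. If each sample is replaced by an execution of $\Pi$, the resulting protocol is computationally $2\eta$-secure on $K$.
\end{lem}
\begin{proof}
See Appendix~\ref{app:transfer}.
\end{proof}

\begin{thm}\label{thm:dichotomy}
If a limit source of $\Pi$ along $K$ is not trivial, then there is an OT on $K$.
\end{thm}
\begin{proof}
See Appendix~\ref{app:dichotomy}.
\end{proof}

We now turn to protocols with inputs. The sets $\calX$ and $\calY$ each carry a symmetric neighbor relation. When an input is a bit, its two values are neighbors. A view now includes the party's input. The \emph{output law} $M^\kappa(o_A,o_B|x,y)$ is the distribution of the two outputs.

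\begin{defn}
A PPT protocol is \emph{computationally $\epsilon$-private} if, for every PPT algorithm $D$, every $y$ and all neighbors $x,x'$,
\[
\Pr\big(D(1^\kappa,\mathsf{view}_B(x,y))=1\big)\le\theta\,\Pr\big(D(1^\kappa,\mathsf{view}_B(x',y))=1\big)+o(1),
\]
and likewise with the parties exchanged. A protocol between unbounded parties, possibly with real-valued messages, is \emph{statistically $\epsilon$-private} if the same inequalities hold for all measurable $D$, with no additive term.
\end{defn}

\begin{defn}
An output law is \emph{separable} if it is a finite sum
\[
M(o_A,o_B|x,y)=\sum_w\alpha_w(x,o_A)\,\beta_w(y,o_B)
\]
with nonnegative factors, such that each of the marginals $\alpha_w(x)\defined\sum_o\alpha_w(x,o)$ and $\beta_w(y)\defined\sum_o\beta_w(y,o)$ changes by a factor of at most $\theta$ between neighbors.
\end{defn}

Statistically private protocols have separable output laws, because the probability of a transcript is a function of $x$ times a function of $y$. Our main result is the following.

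\begin{thm}\label{thm:main}
Let $\Pi$ be computationally $\epsilon$-private, and let $M$ be a limit point of its output laws. If io-OT does not exist, then the following hold.
\begin{enumerate}
\item $M$ is separable.
\item If one of the inputs is a bit, then $M$ is the output law of a statistically $\epsilon$-private protocol with two messages.
\item If $\Pi$ has $R$ messages, where $R$ does not depend on $\kappa$, then $M$ is the output law of a statistically $\epsilon$-private protocol with $R$ messages.
\end{enumerate}
\end{thm}
\begin{proof}
See Appendix~\ref{app:main}.
\end{proof}

Let utility be any continuous function of the output law, such as worst-case accuracy or mean-squared error. In cases 2 and 3, Theorem~\ref{thm:main} says that beating the statistical optimum by a constant, for infinitely many $\kappa$, implies io-OT. There is no loss in the privacy level.

\section{Reductions That Use Only Outputs:\\ An Exact Characterization for One-Bit Inputs}
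\label{sec:boxes}

Let $\calX=\calY=\{0,1\}$, and suppose that both parties receive the same output $o$. Write $M_o(x,y)$ for its probability. We assume that $M$ is \emph{$\epsilon$-private}, meaning that changing one input changes $M_o$ by a factor of at most $\theta$. After discarding outputs that never occur, all entries are positive.

\begin{defn}
A \emph{box} for $M$ takes inputs $x,y$ and draws $(o,L_A,L_B)$, where $o$ has law $M$. The pair $(o,L_B)$ must be $\epsilon$-differentially private in $x$ for each $y$, and $(o,L_A)$ must be so in $y$ for each $x$. A protocol that calls the box receives only $o$. The side information $L_A$ or $L_B$ is added to the view of that party's predictor.

$M$ has an \emph{output-only reduction} if, for every $\eta>0$, some finite protocol is an $\eta$-secure OT with every box for $M$.
\end{defn}

Calls may be adaptive, and the parties may take either role in a call. For a \emph{corner} $(x,y)$ of $M_o$, define
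\[
s\defined\frac{M_o(1-x,y)}{M_o(x,y)},\qquad t\defined\frac{M_o(x,1-y)}{M_o(x,y)},\qquad u\defined\frac{M_o(1-x,1-y)}{M_o(x,y)} .
\]
Let $g(s)\defined(\theta-s)(s-1/\theta)=\Theta s-s^2-1$. This is the largest variance of a variable in $[1/\theta,\theta]$ with mean $s$. The \emph{corner inequality} is
\begin{equation}\label{eq:corner}
(u-st)^2\le g(s)\,g(t).
\end{equation}

For $i\in\{0,1\}$, let $e_i(x)$ equal $\theta$ if $x=i$ and $1$ otherwise. There are unique expansions
\begin{equation}\label{eq:expand}
M_o(x,y)=\sum_i e_i(x)\,b_i(y)=\sum_j d_j(x)\,e_j(y)=\sum_{i,j}q_{ij}\,e_i(x)\,e_j(y),
\end{equation}
whose coefficients depend on $o$. Privacy gives $b_i\ge0$ and $d_j\ge0$, but $q_{ij}$ may be negative. The \emph{canonical box} draws $(o,L_B=i)$ with probability $e_i(x)b_i(y)$, and $(o,L_A=j)$ with probability $d_j(x)e_j(y)$. The two pieces of side information are independent given $(x,y,o)$.

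\begin{defn}
The matrix $M_o$ is \emph{shielded} if all its $q_{ij}$ are nonnegative, or if at some corner
\begin{equation}\label{eq:shield}
(\theta-s)(\theta-t)<st-u\le\sqrt{g(s)g(t)} .
\end{equation}
\end{defn}

In the canonical box, announcing $L_B$ would make the call a product of a function of $x$ and a function of $y$. Alice does not see $L_B$. The next lemma shows that, for estimation, her own side information can be at least as useful.

\begin{lem}\label{lem:shield}
Let $M_o$ be shielded. In the canonical box, for either value of $x$ and every distribution of $Y$ conditional on $(x,o)$, we have $\mmse(Y|L_B)\ge\mmse(Y|L_A)$ conditional on $(x,o)$.
\end{lem}
\begin{proof}
See Appendix~\ref{app:shield}.
\end{proof}

\begin{thm}\label{thm:box}
For an $\epsilon$-private $M$, the following are equivalent.
\begin{enumerate}
\item Inequality \eqref{eq:corner} holds at every corner of every $M_o$.
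\item Every $M_o$ is shielded.
\item No finite protocol is a $\frac1{100}$-secure OT with the canonical box.
\item $M$ has no output-only reduction.
\end{enumerate}
\end{thm}
\begin{proof}
See Appendix~\ref{app:box}.
\end{proof}

When an output-only reduction exists, the qualifier ``infinitely often'' can be dropped.

\begin{cor}\label{cor:ae}
Suppose that the output laws of a computationally $\epsilon$-private protocol converge to a law $M$ that violates \eqref{eq:corner} at some corner. Then there is an OT on $\mathbb N$.
\end{cor}
\begin{proof}
See Appendix~\ref{app:ae}.
\end{proof}

\begin{example}[XOR]
Let $o=x\oplus y$ with probability $a\ge1/2$. At a corner where $o$ is wrong, $s=t=a/(1-a)$ and $u=1$. So \eqref{eq:corner} fails exactly when $a>(\theta^2+1)/(\theta+1)^2$, which is the accuracy of the XOR of two randomized responses. For this mechanism, output-only reductions reach all the way down to the statistical optimum.
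\end{example}

\section{The AND Function}
\label{sec:and}

The \emph{accuracy} of a law with a common output bit is $\min_{x,y}M_{x\wedge y}(x,y)$. Let $\rho^*$ be the largest real root of
\begin{equation}\label{eq:quartic}
\rho\,(\Theta+1-2\rho)\,(2\rho^2-\Theta\rho+\Theta)=2,
\end{equation}
and let $a^*\defined\rho^*/(1+\rho^*)$.

\begin{thm}\label{thm:and}
For every $\epsilon>0$, the following hold.
\begin{enumerate}
\item If a computationally $\epsilon$-private protocol with a common output has accuracy at least $a$ for infinitely many $\kappa$, where $a>a_0$ is a constant, then io-OT exists.
\item Every $\epsilon$-private law with accuracy above $a^*$ has an output-only reduction.
\item Some $\epsilon$-private law with accuracy $a^*$ has no output-only reduction.
\item $a_0<a^*<\theta/(1+\theta)$.
\end{enumerate}
\end{thm}
\begin{proof}
See Appendix~\ref{app:and}.
\end{proof}

\begin{rem}
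Parts 1 and 3 are consistent. A box withholds its side information from the honest parties. In a real protocol, whatever a curious party can compute efficiently can also be computed by the honest one, and Theorem~\ref{thm:dichotomy} makes use of this.
\end{rem}

\section{Numerical Illustration}

The table lists the three accuracy levels for AND, rounded to three decimals.
\begin{center}
\begin{tabular}{c|ccc}
$e^\epsilon$ & statistical, $a_0$ & output-only threshold, $a^*$ & curator\\\hline
2 & 0.593 & 0.611 & 0.667\\
3 & 0.656 & 0.674 & 0.750\\
5 & 0.741 & 0.754 & 0.833
\end{tabular}
\end{center}
For $e^\epsilon=2$, the law in part 3 of Theorem~\ref{thm:and} outputs $1$ with probability about $0.223$, $0.389$ or $0.611$, according as zero, one or two of the inputs equal $1$. No statistically private protocol has this law, and no output-only reduction obtains OT from it. Nevertheless, every efficient, computationally private implementation of it implies io-OT.

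\section{Conclusion}

We showed that OT is necessary for any constant gain over statistical privacy in finite two-party tasks, when one input is a bit or the number of rounds is constant. We also found the exact reach of output-only reductions for one-bit inputs. Together these results answer the question for AND, up to the qualifier ``infinitely often.'' We do not know whether that qualifier can be removed for accuracies between $a_0$ and $a^*$. For larger alphabets and polynomially many rounds, we obtain only separability. Gains that vanish with $\kappa$ are also outside the reach of our limit argument.

\appendix

\section{Proofs from Section~\ref{sec:pic}}

\subsection{Lemma~\ref{lem:trivial}}\label{app:trivial}
\begin{proof}
Suppose that \eqref{eq:criterion} never holds. Take any $\phi(U)$ with values in $[-1,1]$, and let $\psi=\E[\phi|V]$. Then $\E[\phi\psi]=\|\psi\|^2$, so $\|\psi\|^2\le\|\psi\|\,\|\E[\psi|U]\|$. Conditional expectation is an orthogonal projection, so $\psi=\E[\psi|U]$ almost surely. Thus $\psi$ is $\calW$-measurable, and $\E[\phi|V]=\E[\phi|\calW]$. As this holds for every $\phi$, the source is trivial.
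\end{proof}

\subsection{Lemma~\ref{lem:amp}}\label{app:amp}
\begin{proof}
We may assume that some source satisfies the hypotheses, so that $0<r\le\min(\ell_A,\ell_B)$. By symmetry, assume $\ell_A\ge\ell_B$, and multiply $\psi$ by $\ell_B/\ell_A$. Both leakages are now at most $\gamma\defined\ell_B$. The new correlation $r_1$ satisfies $\gamma^2<r_1\le\gamma$, and therefore $\gamma<1$.

\emph{Bits.} Alice draws a sign with mean $\phi(U)$, and Bob draws a sign with mean $\psi(V)$. This is the binary mapping in the proof of \cite[Theorem~3]{wang}. Each party multiplies $n$ independent such signs, which gives signs $A$ and $B$. Let $Z=AB$ and $R=r_1^n$. By independence, $\E Z=R$, and the conditional mean $z$ of $Z$ given either party's data satisfies $\|z\|\le\gamma^n$. As $n\to\infty$, both $R$ and $\gamma^{2n}/R$ tend to zero. The $o(1)$ terms below refer to this limit and are uniform over sources.

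\emph{Repetition.} Let $N=\lceil(\ln3)/(2R)\rceil$. The parties take a block of $N$ independent pairs $(A_j,B_j)$. They announce $A_1A_j$ and $B_1B_j$ for all $j$, and accept if the two lists agree. This happens exactly when $Z_1=\dots=Z_N$, which has probability at least $2^{-N}$. They keep the first accepted block, and a bounded number of trials makes the probability of finding none $o(1)$. Rejected blocks are independent of the contents of the accepted one. In an accepted block,
\[
\frac{\Pr(Z_1=1)}{\Pr(Z_1=-1)}=\Big(\frac{1+R}{1-R}\Big)^N=3+o(1).
\]

Fix a party and condition on $Z_1=\dots=Z_N=\sigma$. The party's $N$ pieces of data are then independent. Each has density $(1+\sigma z)/(1+\sigma R)$ with respect to its unconditional law. For $R\le1/2$, the $\chi^2$-divergence of one piece from that law is $\Var(z)/(1+\sigma R)^2\le4\gamma^{2n}$. For all $N$ pieces it is at most
\[
(1+4\gamma^{2n})^N-1=o(1).
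\]
In an accepted block, the announcements are a function of the party's own data. Hence the party's view and $Z_1$ are within total variation $o(1)$ of being independent.

\emph{Transfer.} Multiply $A_1$ and $B_1$ by a public uniform sign. For either party, the joint law of its view and the two resulting signs is within $o(1)$ of a law with the following form. The party's own sign is uniform, and the product of the signs has mean $1/2$ and is independent of the view. Under such a law, the rest of the view can be simulated from the party's sign.

Run the protocol of Fact~\ref{fact:ck}, with error $\eta/2$, on independent pairs produced in this way. The number of pairs does not depend on $n$, so the total error is at most $\eta$ when $n$ is large.
\end{proof}

\section{Proofs from Section~\ref{sec:views}}

\subsection{Lemma~\ref{lem:transfer}}\label{app:transfer}
\begin{proof}
Let $N$ be the number of samples. The probability that $m\ne m_c$ converges to its value for the limit source, so correctness holds. We treat a PPT predictor on Alice's side; Bob's side is symmetric.

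Let $\zeta=\eta/(8N)$. By martingale convergence, there are $l\ge k$ and a kernel $p(v|U_{\le l})$ with dyadic entries such that
\begin{equation}\label{eq:kernel}
\sum_{v\in\{0,1\}^k}\E\,\big|\Pr(V_{\le k}=v\,|\,U)-p(v|U_{\le l})\big|\le\zeta .
\end{equation}
The indicator that the predictor succeeds can be computed in PPT from Alice's $N$ views and Bob's $N$ strings $V^\kappa_{\le k}$, by running the finite protocol. One sample at a time, replace Bob's string by a draw from $p(\cdot|U^\kappa_{\le l})$.

Consider the $j$th replacement. For each $v$, let $S_v$ be the following test of Alice's $j$th view. It uses $v$ as Bob's $j$th string, generates the other $N-1$ samples itself, and outputs the success indicator. Its coins come from a part of the tape that the first $l$ tests do not read. The replacement changes the success probability by
\[
\sum_v\E\Big[S_v\big(\one\{V^\kappa_{\le k}=v\}-p(v|U^\kappa_{\le l})\big)\Big].
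\]
Each $S_v$ is a coordinate of $U^\kappa$, so this sum converges along $K$. In the limit we may condition on $U$, and \eqref{eq:kernel} bounds its absolute value by $\zeta$.

After all replacements, the execution depends on Alice's views only through the strings $U^\kappa_{\le l}$. The predictor therefore does no better than the best predictor that sees these strings, Alice's coins in the finite protocol, and the transcript. By \eqref{eq:kernel}, each pair of strings has a law within total variation $\zeta+o(1)$ of that of $(U_{\le l},V_{\le k})$. The original success probability is thus at most
\[
\frac{1+\eta}{2}+2N\zeta+o(1),
\]
which is below $(1+2\eta)/2$ for large $\kappa\in K$.
\end{proof}

\subsection{Theorem~\ref{thm:dichotomy}}\label{app:dichotomy}
\begin{proof}
Lemma~\ref{lem:trivial} gives $\phi$ and $\psi$ satisfying \eqref{eq:criterion}. Both sides of \eqref{eq:criterion} are continuous in $L^2$. We may therefore take $\phi$ and $\psi$ to depend on finitely many coordinates, with values still in $[-1,1]$. Apply Lemma~\ref{lem:amp} with $\eta=\eta_0/2$, then Lemma~\ref{lem:transfer}, and then Fact~\ref{fact:wul}.
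\end{proof}

\subsection{Theorem~\ref{thm:main}}\label{app:main}
\begin{proof}
Let the parties draw independent uniform inputs $X$ and $Y$, up to an $o(1)$ sampling error, and run $\Pi$. Choose a limit source $(U,V)$ along a set on which $M^\kappa\to M$. Then $(X,O_A)$ is a function of finitely many coordinates of $U$, and $(Y,O_B)$ is such a function of $V$. The outputs have conditional law $M$.

If a set $C$ depends on finitely many coordinates, membership in $C$ is a test. Hence, for neighbors $x,x'$,
\begin{equation}\label{eq:limitdp}
\Pr(V\in C|x,y)\le\theta\,\Pr(V\in C|x',y).
\end{equation}
These sets form an algebra, so the monotone class theorem extends \eqref{eq:limitdp} to all Borel sets. The same holds for $U$ with the parties exchanged. Since io-OT does not exist, Theorem~\ref{thm:dichotomy} shows that $(U,V)$ is trivial.

\emph{Part 1.} Define the random functions
\[
\alpha(x,o)=|\calX|\Pr(X=x,O_A=o\,|\,\calW),\qquad \beta(y,o)=|\calY|\Pr(Y=y,O_B=o\,|\,\calW).
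\]
Conditional independence gives $M(o_A,o_B|x,y)=\E[\alpha(x,o_A)\beta(y,o_B)]$. It also gives $\Pr(C|x,y)=\E[\one_C\,\alpha(x)\beta(y)]$ for every $C\in\calW$.

Such a $C$ is almost surely an event about $V$. Apply \eqref{eq:limitdp} and sum over $y$, using $\sum_y\beta(y)=|\calY|$. We obtain $\E[\one_C\,\alpha(x)]\le\theta\,\E[\one_C\,\alpha(x')]$ for all $C\in\calW$, so $\alpha(x)\le\theta\alpha(x')$ almost surely. The same argument applies to $\beta$. Finally, the mean of a bounded random vector in finite dimension is a convex combination of finitely many of its values, taken outside any given null set. So $M$ is separable.

\emph{Part 2.} This step follows \cite{kov}. Suppose that $x$ is a bit, and let $e_0,e_1$ be as in Section~\ref{sec:boxes}. The ratio condition lets us write
\[
\alpha_w(x)=\sum_i c_{w,i}\,\frac{e_i(x)}{1+\theta},\qquad c_{w,i}\ge0 .
\]
We have $\sum_w\alpha_w(x)\beta_w(y)=1=\sum_ie_i(x)/(1+\theta)$. Since $e_0$ and $e_1$ are linearly independent, $\sum_wc_{w,i}\beta_w(y)=1$ for all $i$ and $y$.

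Alice sends $i$ with probability $e_i(x)/(1+\theta)$. Bob replies with $w$ with probability $c_{w,i}\beta_w(y)$. They draw their outputs from $\alpha_w(x,\cdot)/\alpha_w(x)$ and $\beta_w(y,\cdot)/\beta_w(y)$. The output law is $M$, and the transcript is $\epsilon$-private in each input. Given the transcript and a party's input, that party's coins are independent of the other input. So the protocol is statistically $\epsilon$-private.

\emph{Part 3.} For $0\le t\le R$, list the values of all tests on the views after $t$ messages, where each view contains all of the party's coins from the start. Pass to a subsequence along which these lists converge jointly, and call the limits $(U_t,V_t)$. Each is a limit source of a truncated protocol, and so it is trivial. Let $\calW_t$ be its common part.

A test of an earlier view is also a test of a later view. Hence $\sigma(U_t)$, $\sigma(V_t)$ and $\calW_t$ increase with $t$. Since $L^2$ is separable, $\calW_t$ is generated up to null sets by a real random variable $W_t$. The variables $U_0$ and $V_0$ are independent, so we may take $W_0$ constant.

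Suppose that Alice sends message $t$. She computes it efficiently from her previous view, so $\sigma(U_t)=\sigma(U_{t-1})$. Therefore $(X,W_t)$ is a function of $U_{t-1}$, and is independent of $Y$ given $W_{t-1}$. It follows that the law of $W_t$ given $(X,Y,W_0,\dots,W_{t-1})$ depends only on $(X,W_{t-1})$. The same holds for Bob's messages.

In the new protocol, the sender of message $t$ draws $W_t$ from this law. At the end, Alice draws $O_A$ given $(X,W_R)$ and Bob draws $O_B$ given $(Y,W_R)$. Triviality of $(U_R,V_R)$ shows that the output law is $M$. The transcript is almost surely a function of $V_R$, and also of $U_R$. So \eqref{eq:limitdp} and its counterpart give statistical privacy, as in Part 2.
\end{proof}

\section{Proofs from Section~\ref{sec:boxes}}

\subsection{Lemma~\ref{lem:shield}}\label{app:shield}
\begin{proof}
Write the distribution of $Y$ as $\pi_yM_o(x,y)$. We may assume $\pi_0,\pi_1>0$, since otherwise both errors vanish. For a nonzero, nonnegative vector $b=(b(0),b(1))$, put
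\[
\langle\pi,b\rangle=\pi_0b(0)+\pi_1b(1),\qquad H(b)=\frac{b(0)b(1)}{\langle\pi,b\rangle},\qquad G(b)=\Theta b(0)b(1)-b(0)^2-b(1)^2 .
\]
Terms with $b_i=0$ are omitted below. By \eqref{eq:expand},
\[
\mmse(Y|L_B)=\pi_0\pi_1\sum_ie_i(x)H(b_i),\qquad \mmse(Y|L_A)=\pi_0\pi_1\sum_jd_j(x)H(e_j).
\]
Let $J$ be the linear form that agrees with $H$ at $e_0$ and $e_1$. Then
\[
\sum_jd_j(x)H(e_j)=J(M_o(x,\cdot))=\sum_ie_i(x)J(b_i).
\]
The quadratic form $b(0)b(1)-J(b)\langle\pi,b\rangle$ vanishes at $e_0$ and $e_1$, so it equals $C\,G(b)$ for a constant $C$. Evaluating at $b=(\pi_1,-\pi_0)$ shows that $C>0$. It therefore suffices to prove that
\begin{equation}\label{eq:goal}
\sum_i\frac{e_i(x)\,G(b_i)}{\langle\pi,b_i\rangle}\ge0 .
\end{equation}
If all $q_{ij}\ge0$, each $b_i$ lies in the cone spanned by $e_0$ and $e_1$. There $G\ge0$, and \eqref{eq:goal} follows.

Otherwise \eqref{eq:shield} holds at some corner. Relabel the inputs so that this corner is $(1,1)$, and let $\Delta=st-u$. By \eqref{eq:shield}, $\Delta$, $g(s)$ and $g(t)$ are positive. In particular $1/\theta<s<\theta$, so both $b_i(1)$ are positive. Define
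\[
\mu_i=\frac{e_i(1)b_i(1)}{M_o(1,1)},\qquad s_i=\frac{e_i(0)}{e_i(1)},\qquad t_i=\frac{b_i(0)}{b_i(1)} .
\]
Then $\mu$ is a distribution on two points, $s_0=\theta$ and $s_1=1/\theta$. Under $\mu$, the variables $s_i$ and $t_i$ have means $s$ and $t$ and covariance $-\Delta$, and $s_i$ has variance $g(s)$. On two points, $t_i$ is an affine function of $s_i$, so
\[
t_i=t-\frac{\Delta\,(s_i-s)}{g(s)} .
\]
By \eqref{eq:shield}, this gives
\[
t_0<t_1=t+\frac{\Delta}{\theta-s},\qquad t_1>\theta,\qquad \sum_i\mu_ig(t_i)=g(t)-\frac{\Delta^2}{g(s)}\ge0 .
\]
Thus $g(t_1)<0<g(t_0)$. The sum in \eqref{eq:goal} equals
\[
M_o(1,1)\sum_i\mu_i\,\omega_i\,g(t_i),\qquad \omega_i=\frac{e_i(x)/e_i(1)}{\pi_0t_i+\pi_1}.
\]
The numerator of $\omega_i$ is $1$ or $s_i$. Since $s_0>s_1$ and $t_0<t_1$, we have $\omega_0\ge\omega_1$. Hence the sum is at least $M_o(1,1)\,\omega_1\sum_i\mu_ig(t_i)\ge0$.
\end{proof}

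\subsection{Theorem~\ref{thm:box}}\label{app:box}
\begin{proof}
\emph{$1\Rightarrow2$.} If some $q_{ij}$ is negative, relabel the inputs so that it is $q_{11}$. Apply the functional $b\mapsto\theta b(1)-b(0)$ to both arguments of \eqref{eq:expand}. At the corner $(1,1)$, this gives
\begin{equation}\label{eq:q11}
(\theta^2-1)^2\,q_{11}=M_o(1,1)\big[(\theta-s)(\theta-t)-(st-u)\big].
\end{equation}
So the left inequality in \eqref{eq:shield} holds, and \eqref{eq:corner} gives the right one.

\emph{$2\Rightarrow3$.} Consider a finite protocol that calls the canonical box. Let $R_A$ and $R_B$ be the private coins, and let $T$ be the transcript, including the outputs of all calls. Let $W$ list the variables $L_B$ of all calls. Each call contributes a factor $e_i(x)b_i(y)$ to the joint probability of $(R_A,R_B,T,W)$. Each message contributes a factor that depends on one party's coins only. Hence $R_A$ and $R_B$ are independent given $(T,W)$. For any $\phi(R_A,T)$ and $\psi(R_B,T)$, it follows that
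\begin{align*}
\E(\phi-\psi)^2&\ge\mmse(\phi|T,W)+\mmse(\psi|T,W)\\
&=\mmse(\phi|T,W,R_B)+\mmse(\psi|T,W,R_A).
\end{align*}

In the last term, replace the entries of $W$ by Alice's own side information, one call at a time. If she supplied $y$ in that call, nothing changes. If she supplied $x$, let $F$ collect $T$, $R_A$ and the current variables of all other calls. Then $F$ determines $x$ and $o$ for this call. Given $F$, each $L\in\{L_A,L_B\}$ depends on $\psi$ only through Bob's input bit $Y$. Conditional on $F$, we therefore have
\[
\mmse(\psi|L)=\mmse(\psi|Y)+\big(\E[\psi|Y=1]-\E[\psi|Y=0]\big)^2\,\mmse(Y|L).
\]
By Lemma~\ref{lem:shield}, replacing $L_B$ by $L_A$ does not increase the error. The same argument applies to Bob. Thus
\begin{equation}\label{eq:invariant}
\E(\phi-\psi)^2\ge\mmse(\phi|\mathsf{view}_B)+\mmse(\psi|\mathsf{view}_A),
\end{equation}
where the views include the side information.

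Suppose that the protocol is an $\eta$-secure OT with $\eta=1/100$. Take $\phi=m_0$ and $\psi=m\,\one\{c=0\}$. Since $|\Pr(c=1)-\frac12|\le\eta/2$,
\[
\E(\phi-\psi)^2\le\tfrac{1+\eta}2+4\eta=0.545 .
\]
We have $\E|\E[m_{1-c}|\mathsf{view}_B]|\le\eta$. Restricting to the event $c=1$ gives
\[
\mmse(\phi|\mathsf{view}_B)\ge\tfrac{1-\eta}2-\eta=0.485 .
\]
Next, $\mmse(m_0\one\{c=0\}|\mathsf{view}_A)=\mmse(c|\mathsf{view}_A)\ge(1-\eta)/4$, and $\|\psi-m_0\one\{c=0\}\|\le2\sqrt\eta$. By the triangle inequality,
\[
\mmse(\psi|\mathsf{view}_A)\ge\big(\tfrac12\sqrt{1-\eta}-2\sqrt\eta\big)^2>0.088 .
\]
These three bounds contradict \eqref{eq:invariant}.

\emph{$3\Rightarrow4$.} This is immediate from the definition.

\emph{$4\Rightarrow1$.} Suppose that \eqref{eq:corner} fails at a corner of $M_o$, which we relabel as $(0,0)$. The parties choose independent inputs $X$ and $Y$, each equal to $1$ with small odds $p$. Let $U$ and $V$ be their views of one call, including the side information.

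Given the output $o$, the pairs $(0,0),(1,0),(0,1),(1,1)$ have weights proportional to $1,ps,pt,p^2u$. Hence $\bar x\defined\E[X|o]=ps+O(p^2)$ and $\bar y\defined\E[Y|o]=pt+O(p^2)$, and
\[
\mathsf{Cov}(X,Y|o)=p^2(u-st)+O(p^3).
\]
For every box, privacy confines Bob's posterior odds on $X$ to $[p/\theta,p\theta]$. So $\E[X|V]$ lies between $x_-=p/(\theta+p)$ and $x_+=p\theta/(1+p\theta)$, and
\[
\Var(\E[X|V]\mid o)\le(x_+-\bar x)(\bar x-x_-)=p^2g(s)+O(p^3).
\]
Similarly, $\Var(\E[Y|U]\mid o)\le p^2g(t)+O(p^3)$. Neither bound depends on the box.

When the output is $o$, let $\phi=X-\bar x$ and $\psi=\pm(Y-\bar y)$, with the sign of $u-st$. Otherwise let $\phi=\psi=0$. This multiplies the covariance and both variances by the same factor $\Pr(o)$. For small $p$, the hypothesis of Lemma~\ref{lem:amp} therefore holds, with $r$, $\ell_A$ and $\ell_B$ depending only on $M$ and $p$. The lemma gives an output-only reduction.
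\end{proof}

\subsection{Corollary~\ref{cor:ae}}\label{app:ae}
\begin{proof}
Take the finite protocol from the proof of $4\Rightarrow1$, with $\eta=\eta_0/2$ and with dyadic input probabilities. Implement each call by the given private protocol. Suppose that correctness, or security against some PPT predictor, fails at level $\eta_0$ for infinitely many $\kappa$.

Choose a limit source of one call along a subset of those $\kappa$. By the argument for \eqref{eq:limitdp}, its conditional law given the inputs is a box for $M$. The finite protocol is $\eta$-secure with this box, and Lemma~\ref{lem:transfer} gives a contradiction. Hence the implemented protocol is computationally $\eta_0$-secure on $\mathbb N$, and Fact~\ref{fact:wul} applies.
\end{proof}

\section{Proofs from Section~\ref{sec:and}}

\subsection{Theorem~\ref{thm:and}}\label{app:and}
\begin{proof}
\emph{Part 1.} The output laws have a limit point with a common output and accuracy at least $a$. If io-OT does not exist, part 2 of Theorem~\ref{thm:main} realizes this law by a statistically $\epsilon$-private protocol. This contradicts the optimality of \eqref{eq:a0} \cite{gmps}.

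\emph{The root $\rho^*$.} Put $\bar w(\rho)=\rho(\Theta+1-2\rho)$. The left side of \eqref{eq:quartic} is $P(\rho)=\bar w(\Theta+\rho-\bar w)$. The function $\bar w$ is concave, and $\bar w(1)=\Theta-1>1$. So there is $\rho_1>1$ with $\bar w(\rho_1)=1$ and $\bar w<1$ beyond $\rho_1$. Now $P(\rho_1)=\Theta+\rho_1-1>2$, while $P(\rho)\to-\infty$ as $\rho\to\infty$. Hence $\rho^*>\rho_1$, and $P<2$ beyond $\rho^*$. Also $0<\bar w(\rho^*)<1$, because $\bar w\le0$ would give $P\le0$.

\emph{Normal form.} Suppose that $M$ satisfies all corner inequalities and has accuracy at least $a>1/2$. At any corner, $st-u\le(g(s)+g(t))/2$. Let $k$ be the entry at the corner, $p$ the average of its two neighbors, and $v$ the opposite entry. The inequality becomes
\begin{equation}\label{eq:cone}
v\ge\frac{2p^2}{k}-\Theta p+k .
\end{equation}
The positive triples $(k,p,v)$ satisfying \eqref{eq:cone} form a convex cone that contains $(1,1,1)$.

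Average $M$ with its transpose. This does not affect \eqref{eq:cone} at the corners $(0,0)$ and $(1,1)$. Then mix $M$ with the two constant laws so that
\[
M_1(1,1)=a,\qquad M_1(0,1)=M_1(1,0)=1-a .
\]
This is possible because, before mixing, $M_1(0,1)\le1-a<a\le M_1(1,1)$. It preserves \eqref{eq:cone} at both corners.

Write $\rho=a/(1-a)$ and $M_1(0,0)=(1-a)w$, where $w>0$. Inequality \eqref{eq:cone}, for $M_0$ at $(1,1)$ and for $M_1$ at $(0,0)$, now reads
\begin{equation}\label{eq:two}
w\le\bar w(\rho),\qquad w+\frac2w\le\Theta+\rho .
\end{equation}

\emph{Part 2.} If $\rho>\rho^*$, then $\bar w(\rho)<1$. Since $w+2/w$ decreases on $(0,1]$, \eqref{eq:two} implies $\bar w+2/\bar w\le\Theta+\rho$. That is, $P(\rho)\ge2$, which is impossible. So a law with accuracy above $a^*$ violates a corner inequality, and Theorem~\ref{thm:box} applies.

\emph{Part 3.} Let $M^*$ be the law in normal form with $\rho=\rho^*$ and $w=\bar w(\rho^*)$. Its accuracy is $a^*$, since $w<1$. Put $\sigma=1/w>1$ and $h(s)=2s+1/s-\Theta$. Both inequalities in \eqref{eq:two} are equalities, and they can be written as
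\begin{equation}\label{eq:h}
h(\rho)=1+\frac{1-1/\sigma}{\rho},\qquad h(\sigma)=\rho .
\end{equation}
The function $h$ increases on $[1,\infty)$. Moreover $h(\theta)=\theta$, and $h(s)\ge s$ for $s\ge\theta$.

Suppose that $\rho\ge\theta$. Then \eqref{eq:h} gives $\sigma\ge\theta$, and hence $\rho\ge\sigma$. It also gives $\rho\le h(\rho)<\sigma$, a contradiction. Thus $\rho<\theta$, and then $\sigma<\theta$ by \eqref{eq:h}.

At the corner $(1,1)$ of $M_0^*$ we have $s=t=\rho$. At the corner $(0,0)$ of $M_1^*$ we have $s=t=\sigma$. In both cases $u=s\,h(s)$, and both $s$ and $h(s)$ lie in $(1,\theta)$. These are the ratios of adjacent entries, so $M^*$ is $\epsilon$-private. Also $h(s)>1$ gives $2s>\Theta$, and therefore
\[
st-u=g(s)>(\theta-s)^2 .
\]
Both matrices satisfy \eqref{eq:shield}. By Theorem~\ref{thm:box}, $M^*$ has no output-only reduction.

\emph{Part 4.} The bound $a^*<\theta/(1+\theta)$ follows from $\rho^*<\theta$. Suppose that a statistically private protocol with a common output has accuracy at least $a^*$. Its law is separable, and agreement forces each nonzero term of the separable sum to be supported on a single output. Hence all its coefficients $q_{ij}$ are nonnegative, and by Theorem~\ref{thm:box} it satisfies the corner inequalities.

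Passing to the normal form with $a=a^*$ keeps the coefficients nonnegative. At $\rho=\rho^*$, the only solution of \eqref{eq:two} is $w=\bar w(\rho^*)$, so the normal form is $M^*$. But $M_0^*$ has $q_{11}<0$, by \eqref{eq:q11} and Part 3. This is a contradiction. Since a statistically private protocol attains $a_0$ \cite{gmps}, we conclude that $a_0<a^*$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{dmns} C.~Dwork, F.~McSherry, K.~Nissim, and A.~Smith, ``Calibrating noise to sensitivity in private data analysis,'' in \emph{TCC}, 2006.
\bibitem{bno} A.~Beimel, K.~Nissim, and E.~Omri, ``Distributed private data analysis: Simultaneously solving how and what,'' in \emph{CRYPTO}, 2008.
\bibitem{mprv} I.~Mironov, O.~Pandey, O.~Reingold, and S.~Vadhan, ``Computational differential privacy,'' in \emph{CRYPTO}, 2009.
\bibitem{mmprtv} A.~McGregor, I.~Mironov, T.~Pitassi, O.~Reingold, K.~Talwar, and S.~Vadhan, ``The limits of two-party differential privacy,'' in \emph{FOCS}, 2010.
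\bibitem{gmps} V.~Goyal, I.~Mironov, O.~Pandey, and A.~Sahai, ``Accuracy-privacy tradeoffs for two-party differentially private protocols,'' in \emph{CRYPTO}, 2013.
\bibitem{gkmps} V.~Goyal, D.~Khurana, I.~Mironov, O.~Pandey, and A.~Sahai, ``Do distributed differentially-private protocols require oblivious transfer?'' in \emph{ICALP}, 2016.
\bibitem{hmss} I.~Haitner, N.~Mazor, R.~Shaltiel, and J.~Silbak, ``Channels of small log-ratio leakage and characterization of two-party differentially private computation,'' in \emph{TCC}, 2019; arXiv:2105.00770.
\bibitem{hmsty} I.~Haitner, N.~Mazor, J.~Silbak, E.~Tsfadia, and C.~Yan, ``Mildly accurate computationally differentially private inner product protocols imply oblivious transfer,'' arXiv:2502.15629, 2025.
\bibitem{wang} H.~Wang, L.~Vo, F.~P.~Calmon, M.~M\'edard, K.~R.~Duffy, and M.~Varia, ``Privacy with estimation guarantees,'' arXiv:1710.00447, 2017.
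\bibitem{kov} P.~Kairouz, S.~Oh, and P.~Viswanath, ``Differentially private multi-party computation: Optimality of non-interactive randomized response,'' arXiv:1407.1546, 2014.
\bibitem{kms} D.~Khurana, H.~K.~Maji, and A.~Sahai, ``Black-box separations for differentially private protocols,'' in \emph{ASIACRYPT}, 2014.
\bibitem{hnoss} I.~Haitner, K.~Nissim, E.~Omri, R.~Shaltiel, and J.~Silbak, ``Computational two-party correlation: A dichotomy for key-agreement protocols,'' in \emph{FOCS}, 2018.
\bibitem{hmst} I.~Haitner, N.~Mazor, J.~Silbak, and E.~Tsfadia, ``On the complexity of two-party differential privacy,'' in \emph{STOC}, 2022.
\bibitem{ck} C.~Cr\'epeau and J.~Kilian, ``Achieving oblivious transfer using weakened security assumptions,'' in \emph{FOCS}, 1988.
\bibitem{kilian} J.~Kilian, ``More general completeness theorems for secure two-party computation,'' in \emph{STOC}, 2000.
\bibitem{maurer} U.~Maurer, ``Secret key agreement by public discussion from common information,'' \emph{IEEE Trans. Inf. Theory}, vol.~39, 1993.
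\bibitem{wul09} J.~Wullschleger, ``Oblivious transfer from weak noisy channels,'' in \emph{TCC}, 2009.
\bibitem{dks} I.~Damg\aa rd, J.~Kilian, and L.~Salvail, ``On the (im)possibility of basing oblivious transfer and bit commitment on weakened security assumptions,'' in \emph{EUROCRYPT}, 1999.
\bibitem{wul07} J.~Wullschleger, ``Oblivious-transfer amplification,'' in \emph{EUROCRYPT}, 2007; full version in Ph.D. thesis, ETH Z\"urich, 2007.
\bibitem{mp} A.~Makur and Y.~Polyanskiy, ``Comparison of channels: Criteria for domination by a symmetric channel,'' \emph{IEEE Trans. Inf. Theory}, vol.~64, 2018.
\bibitem{ggk} A.~Gohari, O.~G\"unl\"u, and G.~Kramer, ``Coding for positive rate in the source model key agreement problem,'' \emph{IEEE Trans. Inf. Theory}, vol.~66, 2020.
\end{thebibliography}

\end{document}
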